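\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\begin{document}

\title{Global solutions for 2d gravity water waves at the critical weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
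We prove global existence, $t^{-1/2}$ decay and modified scattering for two dimensional gravity water waves whose small, smooth initial data lie in an endpoint weighted space with half a power of $|x|$. The earlier global theorems require a full power. As a consequence we find all admissible weights: for a nondecreasing weight $\varpi$, the linear decay estimate holds for the nonlinear flow on a small ball of the $\varpi$-weighted Sobolev space if and only if $\int_0^\infty\varpi^{-2}\,dx<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Consider an incompressible, irrotational fluid of infinite depth below the curve $y=h(t,x)$, $x\in\R$, with unit gravity and no surface tension. Let $\phi$ be the boundary value of the velocity potential and $G(h)$ the normalized Dirichlet--Neumann operator. The motion is governed by
\begin{equation}\label{WW}
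\partial_th=G(h)\phi,\qquad \partial_t\phi=-h-\frac12\phi_x^2+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)}.
\end{equation}
Put $\Lambda=|\partial_x|^{1/2}$ and $u=h+i\Lambda\phi$. The linearization at rest is $\partial_tu+i\Lambda u=0$, and its localized solutions decay like $t^{-1/2}$.

Wu proved local well-posedness \cite{Wu1} and, for small localized data, almost global existence \cite{WuAG}. Global existence and modified scattering are due to Ionescu and Pusateri \cite{IP} and to Alazard and Delort \cite{AD}. Hunter, Ifrim and Tataru \cite{HIT,IT} found a shorter proof at lower regularity, and Wang \cite{Wang} allowed infinite energy. Ai, Ifrim and Tataru \cite{AIT2} then lowered the regularity to a nearly optimal level. All these global theorems control the scaling vector field applied to the solution, so all of them require $x\partial_xu_0$ to lie in an $L^2$-based Sobolev space. For data of size $\e$ with no localization, the longest known lifespan is $\e^{-6}$, by Deng, Ionescu and Pusateri \cite{DIP}.

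In three dimensions, the localization used in \cite{GMS,Wu3} was weakened by Zheng \cite{Zheng} and removed by Ifrim, Pineau and Tataru \cite{IPT}. The two dimensional problem is different, because it is approximated by the focusing cubic Schr\"odinger equation, which has small solitons. For that model, Hayashi and Naumkin \cite{HN} proved sharp decay with the weight $\jb{x}^\delta$, $\delta>1/2$. The heuristic comparison in \cite[Section 1.4]{AIT2} also points to $|x|^{1/2}$ as the critical weight for \eqref{WW}. Here we reach this weight, including the endpoint.

\subsection{The main theorem}
We write $\wh F(\xi)=\int e^{-ix\xi}F\,dx$, and we measure localization by regularity under dilations. Let $\D_\mu F(x)=e^{-\mu}F(e^{-\mu}x)$, so that $\wh{\D_\mu F}(\xi)=\wh F(e^\mu\xi)$, and define
\[
\Omega_m(F;\nu):=\sup_{0\le\mu\le\nu}\|\D_\mu F-F\|_{H^m},\qquad
\|F\|_{X_{N,m}}:=\|F\|_{H^N}+\sum_{j\ge0}2^{j/2}\,\Omega_m(F;2^{-j}).
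\]
If $F$ is supported in $|x|\lesssim2^j$, then $\Omega_m(F;\nu)\lesssim\min(1,2^j\nu)\|F\|_{H^{m+1}}$. Hence, with $\mathcal A_0=\{|x|<2\}$ and $\mathcal A_j=\{2^{j-1}<|x|<2^{j+1}\}$,
\begin{equation}\label{incl}
\|F\|_{X_{N,m}}\lesssim\|F\|_{H^N}+\sum_{j\ge0}2^{j/2}\|F\|_{H^{m+1}(\mathcal A_j)}.
\end{equation}
For $N\ge m$ we also have $\|F\|_{X_{N,m}}\lesssim\|F\|_{H^N}+\|x\partial_xF\|_{H^m}$.

\begin{theo}\label{main}
For each integer $n\ge2$ there are an integer $N_0$ and constants $\ov\e,p>0$ with the following property. Suppose that $u_0=h_0+i\Lambda\phi_0$ satisfies
\[
\e_0:=\|u_0\|_{X_{N_0,n+4}}\le\ov\e .
\]
\begin{itemize}
\item[(i)] (Global existence) The system \eqref{WW} has a unique global solution with these data, and for $t\ge0$
\[
\jb{t}^{-C\e_0^2}\|u(t)\|_{H^{N_0-8}}+\|u(t)\|_{H^n}+\jb{t}^{1/2}\|u(t)\|_{W^{n,\infty}}\lesssim\e_0 .
\]
\item[(ii)] (Modified scattering) There is a function $w_\infty$ such that, for $t\ge1$,
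\[
\Big\|\jb{\xi}^n\Big(e^{it|\xi|^{1/2}}\wh u(t,\xi)-e^{-\frac i\pi\xi^4|w_\infty(\xi)|^2\log t}\,w_\infty(\xi)\Big)\Big\|_{L^2_\xi}\lesssim\e_0t^{-p}.
\]
\end{itemize}
\end{theo}

The second theorem shows that no weaker weight gives the decay in (i).

\begin{theo}\label{sharp}
Let $\varpi:[0,\infty)\to[1,\infty)$ be nondecreasing, let $N_0$ correspond to $n=2$, and fix $N\ge N_0$. Put $\|F\|_\varpi=\sum_{k\le N}\|\varpi(|x|)\partial_x^kF\|_{L^2}$. The following are equivalent.
\begin{itemize}
\item[(a)] $\int_0^\infty\varpi(x)^{-2}\,dx<\infty$.
\item[(b)] There is a constant $C$ such that all data with $\|u_0\|_\varpi$ small enough give global solutions with $\|h(t)\|_{L^\infty}\le C\|u_0\|_\varpi\jb{t}^{-1/2}$.
\end{itemize}
\end{theo}

\begin{rem}
The weights $\jb{x}^\delta$ and $\jb{x}^{1/2}\log^\delta(3+|x|)$ are therefore admissible exactly when $\delta>1/2$. For oscillating data $u_0=\e e^{ix}\jb{x}^{-s}$, the earlier theorems need $s>3/2$, while Theorem \ref{main} needs $s>1$. We also do not use the Fourier $L^\infty$ condition or the weighted condition on the interior velocity in \cite{IP}.
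\end{rem}

\begin{rem}
The gain is in localization only. Our $N_0$ is very large and we assume finite energy, so Theorem \ref{main} does not contain the result of \cite{AIT2}. The obstruction in Theorem \ref{sharp} is linear, and it does not say that solutions break down when (a) fails. We do not decide global existence in that case. Nor do we treat data that are only integrable; for the cubic Schr\"odinger equation, the analogue of (ii) can fail for smooth integrable data \cite{Chen}.
\end{rem}

\subsection{Main ideas in the proof}

\subsubsection{Differences in place of the vector field}
For our data the scaling vector field has infinite energy. We compare instead the solution with its rescaling by a factor $e^\mu$. Both are exact solutions, so the linearized energy estimate of \cite{HIT} bounds their difference by about $\mu^{1/2}t^{C\e^2}$. We integrate that estimate along a segment of data, as in \cite[Section 3]{AIT2}.

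\subsubsection{Removing the loss}
At the endpoint the factor $t^{C\e^2}$ cannot be afforded. The difference at scale $\mu$ describes the part of the wave that starts at distance $1/\mu$ from the origin. This part joins the long range dynamics at time $t\approx\mu^{-2}$, and we show that it does not grow before then. The bounds with a loss are used only in terms that gain a power of $t$.

For $\mu\le t^{-1/2-\beta}$, with $\beta>0$ small, this follows from an analysis of space-time resonances in the spirit of \cite{GMS}. One part of the linearized cubic term is symmetric to leading order, and the other parts oscillate in time. For the remaining $\mu\le t^{-1/2}$ we work near one ray, where the equation reduces to a cubic Schr\"odinger equation in pseudo-conformal form. There we use a normal form in the energy identity for differences. The oscillation we exploit is the one that appears for perturbations of a constant background in the work of Banica and Vega \cite{BV}. The amplitude along the ray is then controlled by the wave packet method of \cite{IT}.

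\subsubsection{Plan of the paper}
Section \ref{strategy} states four propositions, and Section \ref{secmain} derives the theorems from them. The propositions are proved in Sections \ref{secloss}--\ref{secscat}.

\section{Strategy of the proof}\label{strategy}

\subsection{Notation and linear estimates}
We write $D=-i\partial$ and $\Lambda(\xi)=|\xi|^{1/2}$. Fix an even smooth $\varphi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $P_k$ have symbol $\varphi_k(\xi)=\varphi(2^{-k}\xi)-\varphi(2^{1-k}\xi)$, and put
\[
\chi_\lambda(\xi)=\varphi(\xi/\lambda)\big(1-\varphi(2\lambda\xi)\big),\qquad
\|F\|_{Z^m}=\sum_{k\in\mathbb Z}\jb{2^k}^m\|P_kF\|_{L^\infty}.
\]
Fix $0\le\theta\in C_c^\infty((0,1))$ with integral $1$, and let $\theta_r=r^{-1}\theta(\cdot/r)$. Define
\[
\M_\nu=\int\theta_\nu(\mu)\D_\mu\,d\mu,\qquad \wh{\mathcal SF}=\xi\partial_\xi\wh F .
\]
The operator $\mathcal S$ generates the group $\D_\mu$. Integration by parts in $\mu$ gives, for $0<\nu\le1$ and $l\ge1$,
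\begin{equation}\label{moll}
\|(1-\M_\nu)F\|_{H^m}+\nu^l\|\mathcal S^l\M_\nu F\|_{H^m}\lesssim\Omega_m(F;\nu).
\end{equation}
Since $\|F\|_{L^1}^2\lesssim\|\wh F\|_{L^2}\|\partial_\xi\wh F\|_{L^2}$, it follows that
\begin{equation}\label{L1}
\|P_k(\M_\nu-\M_{\nu/2})F\|_{L^1}\lesssim2^{-k/2}\jb{2^k}^{-m}\nu^{-1/2}\,\Omega_m(F;\nu).
\end{equation}
Likewise $\|P_k\M_\nu F\|_{L^1}\lesssim2^{-k/2}\jb{2^k}^{-m}\|F\|_{H^m}$ if $\nu\ge1/2$. We also use the standard dispersive and Strichartz estimates
\begin{equation}\label{disp}
\|e^{-it\Lambda}P_kF\|_{L^\infty}\lesssim|t|^{-1/2}2^{3k/4}\|P_kF\|_{L^1},\qquad
\|e^{-it\Lambda}F\|_{L^4_tZ^m}\lesssim\|F\|_{H^{m+1}}.
\end{equation}

\subsection{Local existence and energy estimates}
We use the holomorphic coordinates of \cite{HIT}. Let $P$ be the projection onto negative frequencies and $\ov P=1-P$. The surface is parametrized by $\al+W(t,\al)$, and $Q$ is the complex velocity potential. We have $PW=W$, $PQ=Q$, and
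\begin{equation}\label{hol}
W_t+\mathcal F(1+W_\al)=0,\qquad Q_t+\mathcal FQ_\al-iW+P\Big[\frac{|Q_\al|^2}{J}\Big]=0,
\end{equation}
where $J=|1+W_\al|^2$ and $\mathcal F=P[(Q_\al-\ov Q_\al)/J]$. Set $U=\Im W+i\Lambda\Re Q$. Then
\begin{equation}\label{WQU}
W=iP(U+\ov U),\qquad W_\al=|D|P(U+\ov U),\qquad Q_\al=-\Lambda P(U-\ov U).
\end{equation}
If $U$ is a solution, so is
\[
U^\mu(t):=e^{2\mu}\D_\mu U(e^{-\mu/2}t).
\]
Put $R=Q_\al/(1+W_\al)$, $\|(w,r)\|_{\mathcal H}=\|w\|_{L^2}+\|\Lambda r\|_{L^2}$, and $\mathcal B(t)=\|(W_\al,Q_\al)(t)\|_{W^{1,\infty}}$. When $\mathcal B$ is small, it dominates both control norms $A$ and $B$ of \cite{HIT}. The following is the only nonlinear result we quote. See \cite[Theorem 1 and Sections 2--4]{HIT}, and also the summary in \cite[Section 1.4]{AIT1}.

\begin{pro}[Hunter--Ifrim--Tataru]\label{HIT}
Let $N\ge2$. The system \eqref{hol} is locally well-posed for small $U_0\in H^{N+2}$, with $\partial_\al^k(W_\al,R)$ continuous in $\mathcal H$ for $k\le N$. The solution continues as long as $\mathcal B$ stays small. On such an interval
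\[
\sum_{k\le N}\|\partial_\al^k(W_\al,R)(t)\|_{\mathcal H}\lesssim e^{C\int_0^t\mathcal B^2}\sum_{k\le N}\|\partial_\al^k(W_\al,R)(0)\|_{\mathcal H}.
\]
Moreover, every solution $(w,q)$ of the linearization of \eqref{hol} satisfies
\[
\|(w,q-Rw)(t)\|_{\mathcal H}\lesssim e^{C\int_0^t\mathcal B^2}\|(w,q-Rw)(0)\|_{\mathcal H}.
\]
\end{pro}

\subsection{The a priori assumptions}
Fix $n\ge2$, $b=1/100$ and $\beta=b/4$. We choose, in this order, $\gamma>0$ small depending on $n$; $\sigma=\gamma/200$; $\kappa\ll\sigma$; $N$ large; and $\e$ small. Put $\e_1=\e^{3/4}$.

The index $m$ is arbitrary, but only finitely many values, depending on $n$, are used. We write $A\lap B$ for
\[
A\lesssim(\jb{t}/\mu)^{C\kappa}B,
\]
where $\mu\in(0,1]$ is the dilation parameter in the estimate, and $\mu=1$ if there is none. A constant $C$ multiplying $\kappa$ or $\gamma$ in an exponent depends only on $n$. Implicit constants may depend on all the parameters except $\e$.

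Let $\mathbb B=\{U_0:\|U_0\|_{X_{N+2,n+2}}\le\e\}$. We assume that for \emph{every} $U_0\in\mathbb B$ the solution exists on $[0,T^*]$ and satisfies
\begin{equation}\label{apriori}
\|U(t)\|_{Z^n}\le\e_1\jb{t}^{-1/2},\qquad t\in[0,T^*].
\end{equation}
All times below lie in $[0,T^*]$.

To a given $U_0\in\mathbb B$ we attach a frequency envelope in the sense of Tao \cite{Tao}:
\[
c(\nu)=\e\nu^\sigma+\sum_{j\ge0}2^{j/2}\Omega_{n+2}(U_0;2^{-j})\min\big(2^j\nu,(2^j\nu)^{-1}\big)^\sigma,\qquad0<\nu\le1 .
\]
It satisfies
\begin{equation}\label{env}
\e\nu^\sigma\le c(\nu)\lesssim\e,\qquad
\frac{c(\nu)}{c(\nu')}\le\max\Big(\frac\nu{\nu'},\frac{\nu'}\nu\Big)^\sigma,\qquad
\int_0^1c(\nu)\frac{d\nu}\nu\lesssim\e .
\end{equation}
The function $B_\nu:=c(\nu)\nu^{1/2}$ is increasing, and $\|U_0^\nu-U_0\|_{H^{n+2}}\lesssim B_\nu$.

\subsection{The main propositions}
All four propositions assume \eqref{apriori}.

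\begin{pro}[Bounds with a small loss]\label{proloss}
We have $\|U(t)\|_{H^N}\lesssim\e\jb{t}^{C\e_1^2}$. There is a normal form variable $V$, which solves the cubic equation \eqref{eqV} below, such that $V$ and its profile $f=e^{it\Lambda}V$ satisfy
\begin{gather}
\|V-U\|_{H^m}+\jb{t}^{1/2}\|V-U\|_{Z^m}\lap\e\jb{t}^{-1/2},\label{VU}\\
\|f(t)\|_{H^m}+\mu^{-1/2}\Omega_m(f(t);\mu)\lap\e.\label{floss}
\end{gather}
\end{pro}

\begin{pro}[Bounds without loss]\label{pronoloss}
If $\nu\le\jb{t}^{-1/2-\beta}$, then $\Omega_{n+2}(f(t);\nu)\lesssim B_\nu$. In particular, for such $\nu$,
\begin{equation}\label{far}
\|P_k(1-\M_\nu)f(t)\|_{L^1}\lesssim\e2^{-k/2}\jb{2^k}^{-n-2},
\end{equation}
and
\begin{equation}\label{fsup}
|\wh f(t,\xi)|\lap\e|\xi|^{-1/2}\jb{\xi}^{-n-2}.
\end{equation}
\end{pro}

\begin{pro}[Decay]\label{prodecay}
We have $\|V(t)\|_{Z^n}\lesssim\e\jb{t}^{-1/2}$.
\end{pro}

\begin{pro}[Asymptotic dynamics]\label{proscat}
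For $1\le t\le t'\le2t$,
\[
\big\|\wh f(t')-e^{-\frac i\pi\xi^4|\wh f(t)|^2\log(t'/t)}\wh f(t)\big\|_{L^2}\lesssim\e t^{-\gamma/4}.
\]
\end{pro}

\section{Proof of the main theorems}\label{secmain}

\subsection{Global existence}
By Proposition \ref{HIT}, \eqref{apriori} holds for small $T^*$. Proposition \ref{prodecay} and \eqref{VU} improve it to $\|U(t)\|_{Z^n}\lesssim\e\jb{t}^{-1/2}$. The Sobolev bounds on $[0,T^*]$ are uniform on $\mathbb B$. Hence all the solutions extend to a common longer interval, on which $\partial_tU$ is uniformly bounded in $Z^n$. So \eqref{apriori} persists, and we may take $T^*=\infty$. With the improved decay, Proposition \ref{proloss} holds with $\e_1$ replaced by $C\e$.

\subsection{Modified scattering}
Let $\Psi_s(z)=ze^{\frac i\pi\xi^4|z|^2s}$ and $F(t)=\Psi_{\log t}(\wh f(t))$. The maps $\Psi_s$ form a group. On the disc given by \eqref{fsup}, $\Psi_s$ has Lipschitz constant $\lap1+|s|$.

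Proposition \ref{proscat} therefore gives $\|F(t')-F(t)\|_{L^2}\lap\e t^{-\gamma/4}$ for $t'\in[t,2t]$. Since $|F|=|\wh f|$, interpolation with \eqref{floss} yields
\[
\|\jb{\xi}^n(F(t')-F(t))\|_{L^2}\lap\e t^{-\gamma/8}.
\]
Thus $F(t)$ converges to some $w_\infty$, and $\|f(t)\|_{H^n}\lesssim\e$. The sequence $\Psi_{-\log t}(F(2^jt))$, $j\ge0$, starts at $\wh f(t)$ and tends to $\Psi_{-\log t}(w_\infty)$. Its $j$-th increment has weighted norm $\lesssim\e(2^jt)^{-\gamma/10}$. This proves Theorem \ref{main}(ii) for $V$, with $p=\gamma/10$.

\subsection{Eulerian variables}
Take $N_0=N+5$. With $\varsigma=\Re W=\Re(2iP\Im W)$, the two sets of unknowns are related by
\begin{equation}\label{change}
\Im W(\al)=h(\al+\varsigma(\al)),\qquad \Re Q(\al)-\phi(\al)=\varsigma(\al)\int_0^1\phi_x(\al+r\varsigma(\al))\,dr .
\end{equation}
For $u_0$ small in $H^{N_0}$, the first equation is solved by contraction in $H^{N_0-1}$, and $\|U_0\|_{H^{N+2}}\lesssim\|u_0\|_{H^{N_0}}$. Subtracting the equations \eqref{change} for two such data gives $\|U_0-U_0'\|_{H^{n+2}}\lesssim\|u_0-u_0'\|_{H^{n+4}}$. The map $u_0\mapsto U_0$ commutes with $e^{2\mu}\D_\mu$. Therefore $U_0\in\mathbb B$ with $\e=C\e_0$.

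At later times $\|\varsigma_\al\|_{L^\infty}\ll1$, so the surface remains a graph. The composition estimates give $\|u(t)\|_{H^{N-3}}\lesssim\e\jb{t}^{C\e^2}$. Write $x+\tilde\varsigma(x)$ for the inverse of $\al+\varsigma(\al)$. As in \eqref{change}, $h-\Im W$ and $\phi-\Re Q$ are products of $\tilde\varsigma$ with averages of $\Im W_\al$ and $\Re Q_\al$. By \eqref{order} below,
\[
\|u-U\|_{H^n}+\jb{t}^{1/2}\|u-U\|_{W^{n,\infty}}\lap\e\jb{t}^{-1/2}.
\]
Together with \eqref{VU}, this transfers all the conclusions to $u$ and proves Theorem \ref{main}.

\subsection{Proof of Theorem \ref{sharp}}
If (a) holds, then $\sum_j2^j\varpi(2^{j-1})^{-2}<\infty$ by monotonicity. By \eqref{incl} and Cauchy--Schwarz, $\|u_0\|_{X_{N_0,6}}\lesssim\|u_0\|_\varpi$. So (b) follows from Theorem \ref{main}.

Assume (b), and let $F\in C_c^\infty$. By the local theory, the solution with data $\e F$, divided by $\e$, tends to $e^{-it\Lambda}F$ in $L^\infty$ as $\e\to0$, for each fixed $t$. Applying (b) to $\e F$ and to $i\e F$ gives $\|e^{-it\Lambda}F\|_{L^\infty}\le2C\|F\|_\varpi t^{-1/2}$. By stationary phase, $t^{1/2}|e^{-it\Lambda}F(t/2)|\to\sqrt{2/\pi}\,|\wh F(1)|$. Hence $|\wh F(1)|\lesssim\|F\|_\varpi$.

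Now take $F=e^{ix}(\theta*G_r)$, where $G_r(x)=\varpi(|x|+1)^{-2}\mathbf 1_{|x|\le r}$. Then $\wh F(1)=\int G_r$ and $\|F\|_\varpi\lesssim(\int G_r)^{1/2}$. So $\int G_r$ is bounded in $r$, which is (a). \qed

\section{Proof of Proposition \ref{proloss}: differences and normal forms}\label{secloss}

\subsection{Energy bounds and differences}
By \eqref{apriori}, the exponentials in Proposition \ref{HIT} are $\lesssim\jb{t}^{C\e_1^2}$. Since $\|R\|_{W^{1,\infty}}\lesssim1$,
\[
\|(w,\Lambda q)\|_{H^{-1}}\lesssim\|(w,q-Rw)\|_{\mathcal H}\lesssim\|(w,\Lambda q)\|_{H^1}.
\]
The set $\mathbb B$ is convex. Differentiating the solution along a segment of data gives a solution of the linearized system. So for $U_0,U_0'\in\mathbb B$,
\begin{equation}\label{lip}
\|U(t)-U'(t)\|_{H^{-1}}\lesssim\jb{t}^{C\e_1^2}\|U_0-U_0'\|_{H^1}.
\end{equation}
The identity $Q_\al=R(1+W_\al)$ gives $\|\Lambda Q_\al\|_{H^{N-1}}\lesssim\|\Lambda R\|_{H^{N-1}}+\|W_\al\|_{H^N}$. Proposition \ref{HIT} and \eqref{lip} with $U_0'=0$ now give $\|U(t)\|_{H^N}\lesssim\e\jb{t}^{C\e_1^2}$.

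Let $0<\mu\le1$, and let $U'$ be the solution with data $e^{-3\mu/2}U_0$. The dilations commute and $\|\D_\mu\|_{H^m\to H^m}\le e^{-\mu/2}$, so the data of $(U')^\mu$ also lie in $\mathbb B$. Apply \eqref{lip} to the pairs $(U,(U')^\mu)$ and $(U,U')$, and rescale the second estimate. This gives $\|U^\mu-U\|_{H^{-1}}\lesssim\e\mu^{1/2}\jb{t}^{C\e_1^2}$. Interpolating this bound and \eqref{apriori} with the $H^N$ bound, we obtain
\begin{equation}\label{base}
\|U^\mu(t)-U(t)\|_{H^m}\lap\e\mu^{1/2},\qquad\|U(t)\|_{Z^m}\lap\e_1\jb{t}^{-1/2}.
\end{equation}

\subsection{Nonlinear expressions}
An \emph{expression} is a function built from $U$ by finitely many sums, products, conjugations, multiplications by constants or by $(1+W_\al)^{-1}$, and applications of $P$, $\Lambda$, $\partial_\al$. We give $U$ order $1$. Orders add under products, a sum has the least order of its terms, and the other operations preserve the order.

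By \eqref{hol}, the time derivative of an expression is an expression. We write $A^\mu$ for the expression $A$ evaluated at $U^\mu$. Every expression is a sum of terms satisfying $A^\mu(t,\al)=e^{l\mu}A(e^{-\mu/2}t,e^{-\mu}\al)$ for some $l$.

\begin{lem}\label{lemorder}
An expression $A$ of order $k$ satisfies
\begin{equation}\label{order}
\|A\|_{Z^m}\lap\e_1^k\jb{t}^{-k/2},\qquad
\|A\|_{H^m}+\mu^{-1/2}\|A^\mu-A\|_{H^m}\lap\e\e_1^{k-1}\jb{t}^{-(k-1)/2}.
\end{equation}
If $k\ge2$ and $t\le\mu^{-1/20}$, then also
\begin{equation}\label{early}
\|A^\mu-A\|_{H^m}\lap\e\mu^{3/5}.
\end{equation}
\end{lem}

\begin{proof}
The bounds \eqref{order} follow from \eqref{base} by induction. The multipliers act on $H^m$ and $Z^m$ with the loss of at most one derivative. For products and for $(1+W_\al)^{-1}$ we use the Leibniz and chain rules. The sum over low frequencies in $Z^m$ then costs a logarithm, because $\|P_jA\|_{L^\infty}\lesssim\min(\|A\|_{L^\infty},2^{j/2}\|A\|_{L^2})$.

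An expression of order at least $2$ is a sum of multipliers applied to products of two expressions. So for \eqref{early} it suffices to bound $A_1(A_2^\mu-A_2)$ and $A_1^\mu(A_2^\mu-A_2)$ in $L^2$. Let $r=\mu^{-2/5}$. On $|\al|\le r$, the mean value theorem gives $|A_2^\mu-A_2|\lap\mu(r+t)\lesssim\mu^{3/5}$, and we put $A_1$ in $L^2$.

For $|\al|\ge r$, let $\nu=\mu^{1/5}$ and compare $A_1(t,\al)$ with the average of $A_1(t,e^{-\nu'}\al)$ over $\nu'\in[0,\nu]$. By Cauchy--Schwarz, this average is $\lap(\nu r)^{-1/2}$. By \eqref{order}, applied to $A_1$ and $\partial_tA_1$, the error is $\lap\nu^{1/2}+\nu\jb{t}$. Hence $|A_1|\lap\mu^{1/10}$ in this region, and we use $\|A_2^\mu-A_2\|_{L^2}\lap\e\mu^{1/2}$. The same argument applies to $A_1^\mu$.
\end{proof}

\subsection{The normal form}
Put
\[
\Xi=W+\ov W,\qquad Y=Q_\al\ov W_\al-\ov Q_\al W_\al,\qquad\Theta=\ov P[W\ov W_\al],
\]
and define
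\[
\widetilde W=W-P[\Xi W_\al]+\partial_\al P[W\Theta],\qquad
\widetilde Q=Q-P[\Xi Q_\al]+P[Q_\al\Theta],\qquad
V=\Im\widetilde W+i\Lambda\Re\widetilde Q .
\]
The quadratic corrections are those of \cite{HIT}. The cubic ones remove a jump in the symbol of the cubic nonlinearity. The map $U\mapsto V$ commutes with scaling. The difference $V-U$ has order $2$, which gives \eqref{VU}.

Expanding \eqref{hol}, we have, modulo expressions of order $4$,
\begin{align*}
W_t&=-Q_\al+PY+W_\al PY-P[Y\Xi_\al],\\
Q_t&=iW-Q_\al^2-P|Q_\al|^2+Q_\al^2W_\al+Q_\al PY+P[|Q_\al|^2\Xi_\al].
\end{align*}
Modulo order $3$,
\[
\Xi_t=-Q_\al-\ov Q_\al+PY-\ov PY,\qquad\Theta_t=-\ov PY-\partial_\al\ov P[W\ov Q_\al].
\]
We substitute these formulas and use that products preserve the ranges of $P$ and of $\ov P$. Modulo order $4$ we obtain $\widetilde W_t+\widetilde Q_\al=\mathcal G$ and $\widetilde Q_t-i\widetilde W=\mathcal K$, where
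\begin{align*}
\mathcal G&=-\partial_\al P\big[\Xi Y+W\partial_\al\ov P[W\ov Q_\al]\big],\\
\mathcal K&=P\big[Q_\al^2W_\al+|Q_\al|^2\Xi_\al+\Xi\,\partial_\al(Q_\al^2+P|Q_\al|^2)-Q_\al\partial_\al\ov P[W\ov Q_\al]-iW\Theta_\al\big].
\end{align*}
Let $\N_3(U)=\Im\mathcal G+i\Lambda\Re\mathcal K$. Then
\begin{equation}\label{eqV}
\partial_tV+i\Lambda V=\N_3(V)+\N_4,
\end{equation}
where $\N_4$ has order $4$. We need three properties of $\N_3$.

\smallskip
(N1) With $V^+=V$ and $V^-=\ov V$, the function $\N_3(V)$ is a finite sum of terms
\[
\mm_0(D)\Big[\mm_3(D)V^{\iota_3}\cdot\mm_*(D)\big(\mm_1(D)V^{\iota_1}\cdot\mm_2(D)V^{\iota_2}\big)\Big].
\]
Each $\mm_j$ is a multiple of $|\xi|^{d_j}\mathbf 1_{\pm\xi>0}$ with $d_j\in\{0,\frac12,1\}$ and $d_0>0$. The inner symbol $\mm_*$ is $1$ or a multiple of $|\xi|\mathbf 1_{\pm\xi>0}$. In particular, for any ordering of the inputs,
\begin{equation}\label{tri}
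\|(1+\Lambda^{-1})\N_3(V_1,V_2,V_3)\|_{H^m}\lesssim\|V_1\|_{H^{m+4}}\|V_2\|_{Z^{m+4}}\|V_3\|_{Z^{m+4}}.
\end{equation}

\smallskip
(N2) The part of $\N_3(V)$ with exactly one conjugated input has Fourier transform
\[
\frac i{4\pi^2}\iint\cc(\xi_1,\xi_2,\xi_3)\wh V(\xi_1)\wh V(\xi_2)\ov{\wh V(\xi_3)}\,d\xi_1d\xi_2,\qquad\xi_1+\xi_2-\xi_3=\xi ,
\]
where $\cc$ is \emph{real} and symmetric in $\xi_1,\xi_2$. Indeed, by \eqref{WQU}, $W_\al$ and $Q_\al$ have real symbols, while $W$, $\Xi$ and $\partial_\al$ have imaginary ones. So $\mathcal G$ and $\mathcal K$ have real symbols. By (N1), $\cc$ is locally Lipschitz where $\xi_1,\xi_2,\xi_3,\xi$ are nonzero.

\smallskip
(N3) We have $\cc(\xi,\xi,\xi)=-\frac12|\xi|^{5/2}$. To see this, take $U=e^{i\xi\al}$ and let $z=e^{-i|\xi|\al}$. Then $W=iz$, $W_\al=|\xi|z$ and $Q_\al=\pm|\xi|^{1/2}z$. Hence $\mathcal G=0$ and $\mathcal K=\xi^2(3z^3-z)$.

\subsection{The profile}
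Let $f^\mu(t)=e^{it\Lambda}V^\mu(t)=e^{2\mu}\D_\mu f(e^{-\mu/2}t)$ and $g_\mu=f^\mu-f$. By \eqref{order} and \eqref{eqV},
\begin{equation}\label{gbounds}
\|f\|_{H^m}+\jb{t}\|\partial_tf\|_{H^m}\lap\e,\qquad
\|g_\mu\|_{H^m}+\jb{t}\|\partial_tg_\mu\|_{H^m}\lap\e\mu^{1/2}.
\end{equation}
The first bound implies
\begin{equation}\label{gD}
\|g_\mu(t)-(\D_\mu-1)f(t)\|_{H^m}\lesssim\e\mu\jb{t}^{C\kappa}.
\end{equation}
This gives \eqref{floss} and completes the proof of Proposition \ref{proloss}. We record the resulting pointwise bounds.

\begin{lem}\label{lempoint}
Suppose that $\|F\|_{H^{m+1}}\le M$ and $\Omega_{m+1}(F;\nu)\le M\nu^{1/2-C\kappa}$ for all $\nu\le1$. Then, for $t\ge1$ and $l\ge0$,
\[
\|P_ke^{-it\Lambda}F\|_{L^\infty}\lap Mt^{-1/2}2^{k/4}\jb{2^k}^{-m},\qquad
|(\xi\partial_\xi)^l\wh{\M_\nu F}(\xi)|\lesssim M\nu^{-l-C\kappa}|\xi|^{-1/2}\jb{\xi}^{-m}.
\]
The first bound also holds for $\M_\nu F$, uniformly in $\nu$.
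\end{lem}

\begin{proof}
For the first bound, sum \eqref{L1} over dyadic $\nu\ge t^{-2}$ and use \eqref{disp}. The remainder is handled by \eqref{moll} and Bernstein's inequality. The function $\M_\nu F$ satisfies the same hypotheses as $F$. The second bound follows from \eqref{L1} if $l=0$, and from \eqref{moll} and Sobolev embedding if $l\ge1$.
\end{proof}

The lemma applies to $f(t)$ with $M\lap\e$. It also applies to increments. Let $L\ge2$, $t\ge1$ and $|t-\tau|\le t/L$. By \eqref{gbounds} and \eqref{gD}, $F=f(t)-f(\tau)$ satisfies $\|F\|_{H^m}\lap\e/L$ and
\[
\Omega_m(F;\mu)\lap\e\min\big(\mu^{1/2}/L+\mu,\ 1/L\big)\lesssim\e\mu^{1/2}L^{-1/2}.
\]
Therefore
\begin{equation}\label{freeze}
\|e^{-it\Lambda}(f(t)-f(\tau))\|_{Z^m}\lap\e t^{-1/2}L^{-1/2}.
\end{equation}
By scaling, the same holds for $f^\mu$.

\section{Proof of Proposition \ref{pronoloss}: bounds without loss}\label{secnoloss}

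By \eqref{gD} it suffices to prove $\|g_\mu(t)\|_{H^{n+2}}\lesssim B_\mu$ for $\mu\le\jb{t}^{-1/2-\beta}$. Then \eqref{far} follows from \eqref{L1} and \eqref{env}, and \eqref{fsup} follows from \eqref{far} and Lemma \ref{lempoint}.

Fix $\mu$, and write $g=g_\mu$ and $w=V^\mu-V$. For $t\le\mu^{-1/20}$, apply \eqref{early} to $V-U$ at time $0$ and to $\N_3(V)+\N_4$. This gives
\[
\|g(t)\|_{H^{n+2}}\lesssim\|U_0^\mu-U_0\|_{H^{n+2}}+\e\mu^{11/20-C\kappa}\lesssim B_\mu .
\]
For later times we claim that
\begin{equation}\label{incr}
\Big|\|g(t_2)\|_{H^{n+2}}^2-\|g(t_1)\|_{H^{n+2}}^2\Big|\lesssim\e^2\mu T^{-\gamma/5}
\end{equation}
whenever $T^{-20}\le\mu\le T^{-1/2-\beta}$ and $T\le t_1\le t_2\le2T$. Summing over dyadic $T\ge\mu^{-1/20}$ gives $\e^2\mu^{1+2\sigma}\le B_\mu^2$, as required.

To prove \eqref{incr} we may assume that $T$ is large. Set
\[
\lambda=T^\gamma,\qquad L=T^{\beta/20},\qquad\rho=T^{1/2}L,\qquad\delta=T^{-1/2}L^3,\qquad\delta'=T^{-1/2}L^5 .
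\]
Factors $T^{C\kappa}$ and $\log T$ can be absorbed into $\lambda^C$. Since $\gamma$ is small, $\lambda^C\le L^{1/2}$ for each constant $C$ below.

\subsection{Freezing the profiles}
Let $\omega(\xi)=\jb{\xi}^{2n+4}$ and
\[
\mathcal J(t)=\Re\big\langle\N_3(V^\mu)-\N_3(V),\,\omega(D)w\big\rangle .
\]
By \eqref{order}, $|\mathcal J|\lap\e^2\mu/T$, and $\N_4$ contributes $\lap\e^2\mu T^{-1/2}$ to \eqref{incr}. For $\tau\in[t_1,t_2]$ put $\vartheta(t)=\theta_{T/L}(\tau-t)$. The integral of $\mathcal J$ over $[t_1,t_2]$ differs from the integral of its averages by $\lap\e^2\mu/L$. So it suffices to show, for each $\tau$, that
\begin{equation}\label{avg}
\Big|\int\vartheta(t)\mathcal J(t)\,dt\Big|\lap\e^2\mu T^{-1}\lambda^{-1/4}.
\end{equation}
Define
\[
f_*=\chi_\lambda(D)\M_{1/\rho}f(\tau),\qquad V_*=e^{-it\Lambda}f_*,\qquad w_*=e^{-it\Lambda}g(\tau).
\]
Lemma \ref{lempoint} gives $\|V_*\|_{Z^m}\lap\e T^{-1/2}$, $|\wh f_*|\le\lambda^C$ and $|\partial_\xi\wh f_*|\le\lambda^C\rho$. Moreover,
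\begin{equation}\label{Vstar}
\int\vartheta(t)\big(\|V-V_*\|_{Z^m}+\|V^\mu-V_*\|_{Z^m}\big)\,dt\lap T^{-1/2}\lambda^{-1/4}.
\end{equation}
Indeed, replacing $f(t)$ and $f^\mu(t)$ by their values at $\tau$ costs $T^{-1/2}L^{-1/2}$, by \eqref{freeze}. The functions $g(\tau)$ and $(1-\M_{1/\rho})f(\tau)$ have $H^{m+1}$ norm $\lap\rho^{-1/2}$. By the Strichartz estimate they cost $(T/L)^{-1/4}\rho^{-1/2}=T^{-1/2}L^{-1/4}$. The cutoff $\chi_\lambda$ costs $T^{-1/2}\lambda^{-1/4}$, by Lemma \ref{lempoint}.

Write $\N_3(V^\mu)-\N_3(V)$ as a sum of trilinear terms with one input $w$ and two inputs from $\{V,V^\mu\}$. On the support of $\vartheta$ we have $\|w-w_*\|_{H^m}\lap\e\mu^{1/2}/L$. By \eqref{tri} and \eqref{Vstar}, we may therefore replace $V,V^\mu$ by $V_*$, $w$ by $w_*$, and $\omega$ by $\omega_\lambda=\omega\chi_\lambda$. It remains to prove
\begin{equation}\label{frozen}
\Big|\Re\int\vartheta(t)\big\langle\N_3'(V_*)w_*,\,\omega_\lambda(D)w_*\big\rangle\,dt\Big|\lesssim\lambda^CL^{-1}T^{-1}\e^2\mu ,
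\end{equation}
where $\N_3'$ is the differential of $\N_3$. From now on $g=g(\tau)$.

\subsection{The nonresonant terms}
In Fourier variables, the terms of \eqref{frozen} are integrals over $\xi_4=\sum_{j\le3}\iota_j\xi_j$ with kernel
\[
K(\Phi)=\int\vartheta(t)e^{it\Phi}\,dt,\qquad\Phi=\Lambda(\xi_4)-\sum_{j\le3}\iota_j\Lambda(\xi_j).
\]
Put $k(\Phi)=\jb{T\Phi/L}^{-2}$. The primitive $K_1(\Phi)=\int\vartheta(t)(it)^{-1}e^{it\Phi}dt$ of $K$ satisfies
\[
T|K_1|+|K|+T^{-1}|K'|\lesssim k .
\]
Three of the four frequencies lie in the support of $\chi_\lambda$, and the fourth has size at most $6\lambda$.

For two or three frequencies, the sum of their $\Lambda$'s exceeds $\Lambda$ of any signed sum of them by at least a constant times the second largest $\Lambda$. Hence $|\Phi|\gtrsim\lambda^{-1/2}$ unless exactly one $\iota_j$ is negative. The same bound holds in the remaining case if the fourth frequency is smaller than $\lambda^{-2}$. On these regions $k\lesssim\lambda L^2T^{-2}$, which is more than enough for \eqref{frozen}.

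By (N2), we are left with the real parts of
\begin{align*}
\mathcal I_1&=i\int_{\mathcal R}K(\Phi)\,\omega_\lambda(\xi_4)\cc(\xi_1,\xi_2,\xi_3)\,\wh g(\xi_1)\wh f_*(\xi_2)\ov{\wh f_*(\xi_3)\wh g(\xi_4)},\\
\mathcal I_2&=i\int_{\mathcal R}K(\Phi)\,\omega_\lambda(\xi_4)\cc(\xi_1,\xi_2,\xi_3)\,\wh f_*(\xi_1)\wh f_*(\xi_2)\ov{\wh g(\xi_3)\wh g(\xi_4)}.
\end{align*}
Here $\mathcal R=\{\xi_1+\xi_2=\xi_3+\xi_4,\ \lambda^{-2}\le|\xi_j|\le6\lambda\}$ and $\Phi=\Lambda(\xi_3)+\Lambda(\xi_4)-\Lambda(\xi_1)-\Lambda(\xi_2)$.

\subsection{Two basic estimates}
For frequencies in this range, $|\Lambda'(\xi)-\Lambda'(\eta)|\ge\lambda^{-C}|\xi-\eta|$. Fix $\xi_1,\xi_4$ and vary $\xi_2$. Then $|\partial\Phi|=|\Lambda'(\xi_3)-\Lambda'(\xi_2)|\ge\lambda^{-C}|\xi_1-\xi_4|$ on a bounded number of intervals. So
\[
\int k(\Phi)\,d\xi_2\lesssim\lambda^C\min\Big(1,\frac L{T|\xi_1-\xi_4|}\Big).
\]
Integrating in $\xi_1$ and using the symmetries of $|\Phi|$, we obtain
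\begin{equation}\label{schur}
\iint_{\mathcal R,\ \xi_j\text{ fixed}}k(\Phi)\lesssim\lambda^CL/T,\qquad j=1,\dots,4 .
\end{equation}
By Cauchy--Schwarz, an integrand bounded by $\lambda^CL^{-2}k(\Phi)|\wh g(\xi_i)\wh g(\xi_j)|$ is therefore acceptable for \eqref{frozen}.

Next, suppose that the frequencies of the two factors $\wh f_*$ differ by at least $\delta$. Move along a line on which the frequencies of the two factors $\wh g$ are fixed. On this line $|\partial\Phi|\ge\lambda^{-C}\delta$. For an amplitude $A$ with $|A|\le\lambda^C$ and $|\partial A|\le\lambda^C\rho$, we integrate by parts:
\begin{equation}\label{ibp}
\int K(\Phi)A=-\int K_1(\Phi)\,\partial\Big(\frac A{\partial\Phi}\Big).
\end{equation}
This gains the factor $\lambda^CT^{-1}(\rho/\delta+\delta^{-2})\lesssim\lambda^CL^{-2}$. Hence such regions are acceptable.

\subsection{The term $\mathcal I_1$}
Here $\xi_2-\xi_3=\xi_4-\xi_1$, so \eqref{ibp} disposes of the region $|\xi_1-\xi_4|\ge\delta$. In the complement, conjugate the integral and exchange $(\xi_1,\xi_2)$ with $(\xi_4,\xi_3)$. Since $\cc$ is real, $2\Re\mathcal I_1$ is the same integral with the symbol
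\[
\omega_\lambda(\xi_4)\cc(\xi_1,\xi_2,\xi_3)-\omega_\lambda(\xi_1)\cc(\xi_4,\xi_3,\xi_2).
\]
This symbol vanishes when $\xi_1=\xi_4$. It is therefore $O(\lambda^C\delta)$, and $\delta\le L^{-2}$.

\subsection{The term $\mathcal I_2$}
By \eqref{ibp} we may insert the cutoff $\varphi((\xi_1-\xi_2)/\delta)$. We split what is left using $\varphi((\xi_3-\xi_4)/\delta')$.

Suppose first that $|\xi_3-\xi_4|\ge\delta'$. Fix $\xi_4$ and $\xi_1-\xi_2$, and vary $\xi_3$. Then
\[
|\partial\Phi|=\big|\Lambda'(\xi_3)-\tfrac12\Lambda'(\xi_1)-\tfrac12\Lambda'(\xi_2)\big|\ge\lambda^{-C}\delta' .
\]
On this region, \eqref{schur} with $j=4$ thus improves by the factor $\delta/\delta'=L^{-2}$. By symmetry the same is true for $j=3$. This part is acceptable.

In the remaining region all four frequencies lie within $O(\delta')$ of each other. Let $\nu=T^{-1/2}L^{-7}$. By the definition of $\M_\nu$, we can write $g=\M_\nu g+\mathcal Sz$ with $\|z\|_{L^2}\lesssim\nu\|g\|_{L^2}$. Since $\mu\le T^{-1/2}L^{-20}$, the bounds \eqref{gD}, \eqref{moll} and \eqref{floss} give
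\[
\|\M_\nu g\|_{L^2}\lap\mu\|\mathcal S\M_\nu f\|_{L^2}+\e\mu\lap\e\mu\nu^{-1/2}\le\e\mu^{1/2}L^{-2}.
\]
Insert this decomposition in the factor $\wh g(\xi_4)$. The term $\M_\nu g$ is acceptable by \eqref{schur}. In the other term, integrate by parts in $\xi_4$ with $\xi_2,\xi_3$ fixed. On $K(\Phi)$ the derivative costs $T|\Lambda'(\xi_4)-\Lambda'(\xi_1)|\le\lambda^CT\delta'$. On the amplitude it costs at most $\lambda^C(\rho+1/\delta)$. The net factor is $\lambda^C\nu T\delta'=\lambda^CL^{-2}$. This proves \eqref{frozen} and the proposition. \qed

\section{Proof of Proposition \ref{prodecay}: decay along rays}\label{secdecay}

\subsection{A lemma on the Schr\"odinger equation}
Let $I_t=\{|y|\le t^{-1/2+5b}\}$ and $\Delta_sv(y)=v(y+s)-v(y)$. The next lemma uses only the properties \eqref{env} of $c$.

\begin{lem}\label{NLS}
Let $t_0$ be large and $a>0$. Suppose that $v$ is smooth in $y$, $C^1$ in $t\in[t_0,t_1]$, and solves
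\begin{equation}\label{model}
v_t+it^{-2}v_{yy}=-iat^{-1}|v|^2v+E .
\end{equation}
Assume:
\begin{itemize}
\item[(H1)] $\|E\|_{L^2(I_t)}\lesssim\e t^{-5/4-b}$ and $\|v_y\|_{L^2(I_t)}\lesssim\e t^{1/4+3b+\beta}$;
\item[(H2)] $a(\|v\|_{L^\infty}+\e)^2\lesssim\e_1^2$ and $\|v(t_0)\|_{L^\infty}\lesssim\e$;
\item[(H3)] $\|\Delta_sv(t)\|_{L^2}\lesssim B_{|s|}$ if $|s|\le t^{-1/2-\beta}$, or if $t=t_0$ and $|s|\le t_0^{-1/2}$.
\end{itemize}
Then $|v(t,0)|\lesssim\e$ on $[t_0,t_1]$.
\end{lem}

\begin{proof}
Put $\varphi^s(y)=\varphi(y/s^{1-9b})$ and
\[
\mathcal E(s,t)=\sup_{|s'|\le s}\|\varphi^s\Delta_{s'}v(t)\|_{L^2}.
\]
Let $M$ be the supremum of $\mathcal E(s,t)/B_s$ over $t\in[t_0,t_1]$ and $0<s\le t^{-1/2}$. If necessary, increase $M$ so that it is at least $1$ and at least the constant in (H3). Then $M$ is continuous in $t_1$, and $M\lesssim1$ when $t_1=t_0$. We first show that $M\lesssim1$ for all $t_1$.

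\smallskip
\emph{Step 1: the equation for differences.} Fix $|s'|\le s$, and consider times with $t^{-1/2-\beta}\le s\le t^{-1/2}$. At the first such time $t_*\ge t_0$, (H3) gives $\mathcal E(s,t_*)\lesssim B_s$. For these times
\[
t^{-1/2+4b}\le s^{1-9b}\ll t^{-1/2+5b}.
\]
Let $\zeta=\Delta_{s'}v$ and $H=\varphi^s\zeta$. Then
\[
H_t+it^{-2}H_{yy}=F:=-iat^{-1}\varphi^s\Delta_{s'}(|v|^2v)+E',
\]
where, by (H1) and \eqref{env},
\[
\|E'\|_{L^2}\lesssim\|E\|_{L^2(I_t)}+t^{-2}s^{-1+9b}\|v_y\|_{L^2(I_t)}\lesssim\e t^{-5/4-b}\lesssim t^{-1-b/2}B_s .
\]
In particular $\|F\|_{L^2}\lesssim MB_s/t$. Let $J\subset[T,2T]$ be an interval of such times. The $L^4L^\infty$ Strichartz estimate, in the time variable $1/t$, gives
\begin{equation}\label{Hstr}
\int_J\|H\|_{L^\infty}\frac{dt}t\lesssim T^{1/4}MB_s .
\end{equation}
With $\tilde v=v+\zeta/2$, we have $\Delta_{s'}(|v|^2v)=2|\tilde v|^2\zeta+\tilde v^2\ov\zeta+\frac14|\zeta|^2\zeta$. Hence
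\begin{equation}\label{Hen}
\frac d{dt}\|H\|_{L^2}^2=\frac{2a}t\Im\int\tilde v^2\ov H^2\,dy+O\big(t^{-1-b/2}MB_s^2\big).
\end{equation}

\smallskip
\emph{Step 2: oscillation.} Let $L=1/(s\sqrt T)$, so that $1\le L\lesssim T^\beta$. We claim that
\begin{equation}\label{osc}
\Big|\int_J\frac at\int\tilde v^2\ov H^2\,dy\,dt\Big|\lesssim\e_1^2M^3L^{-1/16}B_s^2 .
\end{equation}
For bounded $L$ this follows from (H2), so assume that $L$ is large. Define
\[
s_1=T^{-1/2}L^{-1/8},\qquad s_2=T^{-1/2}L^{-1/2}=sL^{1/2},\qquad\mathcal Y=\{|y|\le3s^{1-9b}\}.
\]
Both $\varphi^{s_1}$ and $\varphi^{s_2}$ equal $1$ on the double of $\mathcal Y$, and Step 1 applies on $J$ with $s_1$ in place of $s$.

Let $v_1=\theta_{s_1}*\tilde v$. The difference $\tilde v-v_1$ is an average of translates of $\Delta_{s''}v$ with $|s''|\le s_1$. So \eqref{Hstr} gives
\[
\int_J\|\tilde v-v_1\|_{L^\infty(\mathcal Y)}\frac{dt}t\lesssim T^{1/4}MB_{s_1}\lesssim M\e L^{-1/16}.
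\]
We may thus replace $\tilde v$ by $v_1$ in \eqref{osc}.

Next write $H=\theta_{s_2}*H+\partial_yG$, where $G=k*H$ and $k$ is bounded and supported in $[0,s_2]$. Then $G$ is supported in $\mathcal Y$, $\|G\|_{L^2}\lesssim s_2MB_s$ and $\|G_y\|_{L^2}\lesssim MB_s$. Since $\theta_{s_2}'$ has mean zero, $\partial_y(\theta_{s_2}*v)$ is $s_2^{-1}$ times a bounded average of differences at scales at most $s_2$. Commuting $\varphi^s$ with the convolution, we get
\[
\|\theta_{s_2}*H\|_{L^2}\lesssim\Big(\frac s{s_2}+\frac{s_2}{s^{1-9b}}\Big)\mathcal E(s_2,t)\lesssim ML^{-1/5}B_s .
\]
We may thus replace $H$ by $G_y$.

Finally, $G_t+it^{-2}G_{yy}=k*F$, so
\begin{align*}
\frac{2i}t\int v_1^2\ov G_y^2\,dy={}&-\frac d{dt}\int tv_1^2\ov G^2\,dy+\int\partial_t(tv_1^2)\ov G^2\,dy\\
&-\frac{2i}t\int\partial_y(v_1^2)\ov G\,\ov G_y\,dy+2t\int v_1^2\,\ov G\,\ov{k*F}\,dy .
\end{align*}
Let $A=\|v\|_{L^\infty}+\e$. On $\mathcal Y$ we have $|v_1|\le A$ and $|\partial_yv_1|\lesssim A/s_1$. By \eqref{model} and (H1), also $|\partial_tv_1|\lesssim AL^{1/4}/T$. After integration over $J$, the four terms on the right are bounded by $A^2M^2B_s^2$ times
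\[
L^{-1},\qquad L^{-3/4},\qquad L^{-3/8},\qquad L^{-1},
\]
respectively. This proves \eqref{osc}.

Integrate \eqref{Hen} from $t_*$ and sum \eqref{osc} over dyadic $T$. We obtain $M^2\lesssim1+M+\e_1^2M^3$. By continuity in $t_1$, $M\lesssim1$.

\smallskip
\emph{Step 3: the amplitude.} Let $r=t^{-1/2}$ and $\Gamma(t)=\int\theta_r(y)v(t,y)\,dy$. The function $\partial_t\theta_r-it^{-2}\theta_r''$ is supported in $[0,r]$, has mean zero, and is $O(t^{-1}r^{-1})$. So \eqref{model} gives
\begin{equation}\label{ode}
\Big|\dot\Gamma+\frac{ia}t|\Gamma|^2\Gamma\Big|\lesssim\frac1{tr}\int_0^r|v-\Gamma|\,dy+\e t^{-1-b}.
\end{equation}
The first term on the right is $\lesssim t^{-1}r^{-1/2}\mathcal E(r,t)\lesssim t^{-1}c(t^{-1/2})$. By \eqref{env} and (H2), $|\Gamma|\lesssim\e$. Telescoping the averages at the scales $2^{-j}r$, we find
\[
|v(t,0)-\Gamma(t)|\lesssim\sum_{j\ge0}(2^{-j}r)^{-1/2}\mathcal E(2^{-j}r,t)\lesssim\sum_{j\ge0}c(2^{-j}r)\lesssim\e .\qedhere
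\]
\end{proof}

\subsection{The equation near a ray}
Fix $\xi_0\ne0$. With $C_0$ a large constant, put
\[
t_0=C_0\max\big(|\xi_0|,|\xi_0|^{-1}\big)^{1/\gamma},\qquad
q=\tfrac18|\xi_0|^{-3/2},\qquad
a=\tfrac12|\xi_0|^{5/2},\qquad
\varrho=|\xi_0|^{1/16}\jb{\xi_0}^{-n-1}.
\]
We consider $t\ge t_0$, and write $A\preceq B$ for $A\lesssim t^{C\gamma}B$. Thus all fixed powers of $|\xi_0|$ are $\preceq1$, and so is $1/\varrho$. We take $\gamma$ so small that $C\gamma\le\beta/2$.

The quadratic Taylor polynomial of $\Lambda$ at $\xi_0$ is
\[
\Lambda_2(\xi)=\Lambda(\xi_0)+\Lambda'(\xi_0)(\xi-\xi_0)-q(\xi-\xi_0)^2 .
\]
Let $\ell=t^{-1/2+6b}$. Let $\Pi$ be the multiplier $\varphi(\sqrt q(D-\xi_0)/\ell)$, and define $\Pi'$ in the same way with $\ell/10$. Put $\psi=\Pi V$, and define $v$ by
\[
\psi(t,\al)=t^{-1/2}e^{i(\xi_0\al-\Lambda(\xi_0)t-ty^2/4)}v(t,y),\qquad\al=t\big(\Lambda'(\xi_0)+\sqrt q\,y\big).
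\]
Under this change of variables, $\partial_t+i\Lambda_2(D)$ becomes $\partial_t+it^{-2}\partial_y^2$. Let $\mathcal T$ be the set of $\al$ with $y\in I_t$. Then $|\mathcal T|^{1/2}\preceq t^{1/4+5b/2}$.

\begin{lem}\label{lemmodel}
The function $v$ solves \eqref{model} with $\|E\|_{L^2(I_t)}\preceq\e t^{-5/4-2b}$.
\end{lem}

\begin{proof}
We must bound $(\partial_t+i\Lambda_2(D))\psi+ia|\psi|^2\psi$ in $L^2(\mathcal T)$. Let $\nu=t^{-1/2-4b}$, $\lambda=t^{20b}$ and $V^\flat=e^{-it\Lambda}\M_\nu f$. Decompose $V=\psi'+V_1+V_2+V_3$, where
\[
\psi'=\Pi'V^\flat,\qquad V_1=V-V^\flat,\qquad V_2=(1-\chi_\lambda(D))V^\flat,\qquad V_3=(\chi_\lambda(D)-\Pi')V^\flat .
\]
By Lemma \ref{lempoint}, all four pieces are $\preceq\e t^{-1/2}$ in $Z^m$, and
\[
\|V_1\|_{H^m}\preceq\e t^{-1/4-2b},\qquad\|V_2\|_{Z^m}\preceq\e t^{-1/2-5b}.
\]

We use the following nonstationary phase bound. Let $\mm$ be a smooth symbol supported in $\operatorname{supp}\chi_\lambda$. Suppose that $|\mm^{(l)}|\preceq\lambda t^{l/2}$ and that $\mm$ vanishes for $\sqrt q|\xi-\xi_0|\le\ell/10$. Then
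\begin{equation}\label{NS}
|\mm(D)V^\flat|\lesssim\e t^{-10}\quad\text{on the doubled interval }2\mathcal T .
\end{equation}
To see this, integrate by parts repeatedly in $\xi$. Where $|\xi-\xi_0|\le|\xi_0|/2$, the derivative $\al-t\Lambda'(\xi)$ of the phase is at least $t^{1/2+6b-C\gamma}$, and a derivative of the amplitude costs at most $t^{1/2+4b+C\gamma}$. Elsewhere the derivative of the phase is at least $t^{1-C\gamma}$, and a derivative of the amplitude costs at most $t^{1/2+24b+C\gamma}$.

By \eqref{eqV},
\[
(\partial_t+i\Lambda_2(D))\psi=\Pi\N_3(V)+\Pi\N_4+i(\Lambda_2(D)-\Lambda)\psi+(\partial_t\Pi)V .
\]
The second and third terms are $\preceq\e(t^{-3/2}+\ell^3)$ in $L^2$, which suffices. Splitting $V=V^\flat+V_1$ and using \eqref{NS}, we get
\begin{equation}\label{cut}
t\|(\partial_t\Pi)V\|_{L^2(\mathcal T)}+\|\psi-\psi'\|_{L^2(\mathcal T)}\preceq\e t^{-1/4-2b}.
\end{equation}

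Now expand $\Pi\N_3(V)$. Terms containing $V_1$ are acceptable by \eqref{tri}. Terms containing $V_2$ are $\preceq\e t^{-3/2-5b}$ in $L^\infty$, and so are acceptable in $L^2(\mathcal T)$.

Terms containing $V_3$ are $\preceq\e t^{-2}$ on $\mathcal T$. Indeed, in (N1) the factor containing $V_3$ is negligible on $2\mathcal T$ by \eqref{NS}. The kernel of $\mm_*(D)$ is $O(|\al|^{-2})$ away from the origin, so the exterior of $2\mathcal T$ contributes $\preceq t^{-1/2}\cdot\e t^{-3/2}$ on $\frac32\mathcal T$. The kernel of $\Pi\mm_0(D)$ decays rapidly beyond distance $t^{1/2}$.

It remains to treat $\Pi\N_3(\psi')$. Its terms have frequencies near $\pm\xi_0$ or $\pm3\xi_0$. The operator $\Pi$ removes all but the part described in (N2), and acts as the identity on that part. Each multiplier in (N1) acts on a function with spectrum within $O(\ell/\sqrt q)$ of one point. Replacing the multiplier by its value at that point costs a factor $\preceq\ell$ in $L^\infty$. This is true also for $\mm_*$ at the origin, since $|\xi|\mathbf 1_{\pm\xi>0}\varphi(\xi/\ell)$ has a kernel of $L^1$ norm $O(\ell)$. By (N3),
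\[
\|\Pi\N_3(\psi')+ia|\psi'|^2\psi'\|_{L^\infty}\preceq\e\ell t^{-3/2}.
\]
Finally, \eqref{cut} allows us to replace $\psi'$ by $\psi$ in $|\psi'|^2\psi'$.
\end{proof}

\begin{lem}\label{lemray}
For $t\ge t_0$ we have $|v(t,0)|\lesssim\e\varrho$.
\end{lem}

\begin{proof}
We apply Lemma \ref{NLS} to $v/\varrho$, with coefficient $a\varrho^2\lesssim1$. The bound on $E$ is Lemma \ref{lemmodel}. For (H2), note that $a\|v\|_{L^\infty}^2\lesssim t\|V\|_{Z^2}^2\lesssim\e_1^2$. Also, by Lemma \ref{lempoint},
\[
\|v(t_0)\|_{L^\infty}\lesssim\e t_0^{C\kappa}|\xi_0|^{1/4}\jb{\xi_0}^{-n-2}\lesssim\e\varrho .
\]

For the other hypotheses we use the formula
\begin{equation}\label{vform}
v(t,y)=\frac{\sqrt t}{2\pi\sqrt q}\int e^{it(\eta+y/2)^2}\varphi(\eta/\ell)\,e^{it(\Lambda_2-\Lambda)(\xi)}\wh f(t,\xi)\,d\eta,\qquad\xi=\xi_0+\eta/\sqrt q .
\end{equation}
Let $v[F]$ denote this integral with $F$ in place of $f$, and let $\mathcal W=\{\sqrt q|\xi-\xi_0|\le2\ell\}$. The $\eta$-derivative of $\varphi(\eta/\ell)e^{it(\Lambda_2-\Lambda)}$ is $O(1/\ell)$. By Plancherel's theorem,
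\begin{align*}
\|v[F]\|_{L^2}+(t\ell)^{-1}\|\partial_yv[F]\|_{L^2(I_t)}&\lesssim|\xi_0|^{3/8}\|\wh F\|_{L^2(\mathcal W)},\\
\|\partial_yv[F]\|_{L^2}&\lesssim|\xi_0|^{9/8}\|\partial_\xi\wh F\|_{L^2(\mathcal W)}+(q\ell)^{-1/2}\|\wh F\|_{L^\infty(\mathcal W)} .
\end{align*}
For the second line, move the derivative from $y$ to $\eta$ and integrate by parts.

Apply the first line to $(1-\M_\nu)f$ and the second to $\M_\nu f$. By \eqref{fsup}, $|\wh{\M_\nu f}|\preceq\e$ on $\mathcal W$, uniformly in $\nu$. The choice $\nu=1/(t\ell)$ gives $\|v_y\|_{L^2(I_t)}\preceq\e t^{1/4+3b}$, which completes (H1).

The choice $\nu=s\le t^{-1/2}$ gives
\[
\|\Delta_{\pm s}v\|_{L^2}\lesssim\big(|\xi_0|^{3/8}+|\xi_0|^{1/8}\big)\jb{\xi_0}^{-n-2}\,\Omega_{n+2}(f(t);s)+\e s\,t^{1/4-3b+C\gamma}.
\]
The last term is $\lesssim\varrho\e s^{1/2+\sigma}\le\varrho B_s$. The coefficient of $\Omega_{n+2}$ is $\lesssim\varrho t_0^{-\gamma/16}$. Hence (H3) follows from Proposition \ref{pronoloss} when $s\le t^{-1/2-\beta}$. In the remaining case $t=t_0$ it follows from \eqref{floss}, because $\sigma+C\kappa\le\gamma/16$.
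\end{proof}

\subsection{Conclusion}
For $t\le1$ the proposition follows from the Sobolev bounds. For $t\ge1$ it suffices to prove
\begin{equation}\label{Pk}
\|P_kV(t)\|_{L^\infty}\lesssim\e t^{-1/2}2^{k/16}\jb{2^k}^{-n-1}.
\end{equation}
If $t\le C_02^{(|k|+3)/\gamma}$, this follows from Lemma \ref{lempoint}, since $\kappa\ll\gamma$.

Otherwise, write $V=V^\flat+V_1$ as above. By \eqref{far} and \eqref{disp}, $P_kV_1$ satisfies \eqref{Pk}. By nonstationary phase, $P_kV^\flat(t,\al)=O(\e t^{-10})$ unless $\al=t\Lambda'(\xi_0)$ for some $\xi_0$ with $2^{k-3}\le|\xi_0|\le2^{k+3}$. At such a point $t\ge t_0(\xi_0)$, and \eqref{NS} gives
\[
P_kV^\flat=P_k\Pi V^\flat+O(\e t^{-10})=\varphi_k(\xi_0)\big(\psi-\Pi V_1\big)+O(\e\ell t^{-1/2+C\gamma}).
\]
Here $|\psi|=t^{-1/2}|v(t,0)|$ is bounded by Lemma \ref{lemray}, and $\Pi V_1$ is bounded in the same way as $P_kV_1$. This proves \eqref{Pk}. \qed

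\section{Proof of Proposition \ref{proscat}: modified scattering}\label{secscat}

Let $\Sigma=\{\xi_0:t_0(\xi_0)\le t\}$. Off $\Sigma$ we have $|\xi|\lesssim t^{-\gamma}$ or $|\xi|\gtrsim t^\gamma$. There \eqref{tri} and \eqref{order} give $\|\wh f(t')-\wh f(t)\|_{L^2(\Sigma^c)}\lap\e t^{-\gamma/2}$. Also $\xi^4|\wh f|^2\lap t^{-\gamma}$ there, by \eqref{fsup}. So the estimate holds off $\Sigma$.

For $\xi_0\in\Sigma$ and $s\in[t,t']$, put $C_*=e^{i\pi/4}(4\pi q)^{-1/2}$ and
\[
e(s,\xi_0)=\sup_{0\le y\le s^{-1/2}}\big|v(s,y)-C_*\wh f(s,\xi_0)\big| .
\]
In \eqref{vform}, replace $e^{is(\Lambda_2-\Lambda)}$ by $1$ and $\wh f(s,\xi)$ by $\wh f(s,\xi_0)$. What remains is a Fresnel integral, equal to $C_*\wh f(s,\xi_0)+O(\e t^{-10})$. Hence
\[
e(s,\xi_0)\preceq\e t^{3/2}\ell^4+t^{1/2}\int_{|z|\le t^{C\gamma}\ell}\big|\wh f(s,\xi_0+z)-\wh f(s,\xi_0)\big|\,dz .
\]
By \eqref{moll} with $\nu=\ell$ and by \eqref{floss}, the integrand has $L^2_{\xi_0}(\Sigma)$ norm $\preceq\e\ell^{1/2}$. Since $|\Sigma|\preceq1$, we get
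\[
\|e(s)\|_{L^2(\Sigma)}\preceq\e t^{-1/4+9b}.
\]

The amplitude $\Gamma$ associated with $v$ satisfies $|\Gamma-C_*\wh f|\le e$ and $a|\Gamma|^2\lesssim1$. By \eqref{ode},
\[
\Big|\dot\Gamma+\frac{ia}s|\Gamma|^2\Gamma\Big|\lesssim\frac{e+\e t^{-b}}t .
\]
Gronwall's inequality on $[t,t']$ now gives
\[
\big\|\Gamma(t')-e^{-ia|\Gamma(t)|^2\log(t'/t)}\Gamma(t)\big\|_{L^2(\Sigma)}\preceq\e t^{-b}.
\]
Replace $\Gamma$ by $C_*\wh f$, using \eqref{fsup}, and observe that $a|C_*|^2=\xi_0^4/\pi$. This gives the estimate on $\Sigma$. \qed

\end{document}
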